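\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\eorb}{e_{\rm orb}}
\newcommand{\etop}{e_{\rm top}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\NS}{NS}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

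\begin{document}

\title[The Alexander module and one singular point]
{The Alexander module of a plane curve and its restriction to one singular point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\zeta\ne1$ be a root of the Alexander polynomial of a reduced plane curve, and let $\ell$ be the largest multiplicity of $\zeta$ in the local Alexander polynomial of a singular point. We show that the multiplicity of $\zeta$ is at most $\ell+c$, where $c$ is an absolute constant. Nothing is assumed about the degree, the components or the singularities, and the bound is optimal up to the value of $c$. We also prove the explicit bound $6\ell+6$. For irreducible curves with nodes and cusps it replaces the bound $\frac53d-2$ of Cogolludo-Agust\'{\i}n and Libgober on the degree of the Alexander polynomial by $24$. Both bounds extend to non-reduced curves, and they apply to Mordell-Weil groups of elliptic threefolds with $j=0$.
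\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The roots $\zeta\neq1$ of the Alexander polynomial of a plane curve come from its singular points. By Libgober's Divisibility Theorem (cf.~\cite{Li}), the multiplicity of such a root is at most the sum of its local multiplicities. In this paper we show that the sum can be replaced by its largest term, at the cost of an absolute additive constant.

Let $F=F_1^{\e_1}\cdots F_r^{\e_r}$ be the factorization of a form in three variables, with $\gcd(\e_i)=1$, and let $\cC=\bigcup\cC_i\subset\PP^2$ be the reduced curve, of degree $d$, on which it vanishes. As in~\cite{CL}, we write $\Delta_{\cC,\e}$ for the Alexander polynomial of the complement of $\cC$ in a generic affine chart, relative to the homomorphism taking a meridian of $\cC_i$ to $\e_i$. The local Alexander polynomial at $P\in\Sing\cC$ is denoted by $\Delta_{\cC,\e,P}$. We omit $\e$ when $F$ is reduced.

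For irreducible curves with only nodes and cusps, Cogolludo-Agust\'{\i}n and Libgober~\cite{CL} identified $\deg\Delta_\cC$ with a Mordell-Weil rank and deduced that $\deg\Delta_\cC\le\frac53d-2$. They also gave bounds linear in $\deg F$ for the roots of orders $3$, $4$ and $6$, under restrictions on the singularities. For nodes and cusps, Kloosterman~\cite{K1} lowered the coefficient $\frac53$ to about $0.89$, asymptotically in $d$. Our main result does not involve the degree and allows all singularities.

\begin{theorem}\label{main}
There is an absolute constant $c$ with the following property. Let $F$ be as above, and let $\zeta\in\CC^*$ satisfy $\zeta^{\e_i}\ne1$ for all $i$. Let $s$ be the multiplicity of $\zeta$ as a root of $\Delta_{\cC,\e}$, and let $\ell$ be its largest multiplicity in one of the polynomials $\Delta_{\cC,\e,P}$. Then
\[
s\le \ell+c\qquad\text{and}\qquad s\le 6\ell+6 .
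\]
\end{theorem}

For every $\ell$ there are curves with $s\ge\ell$, so the first inequality is optimal up to the value of $c$. The condition on $\zeta$, which for reduced $F$ just says $\zeta\ne1$, cannot be dropped (cf.~section~\ref{sec-ex}).

Theorem~\ref{main} follows from a statement about rank one local systems. Let $U=\PP^2\setminus\cC$, and let $\chi$ be a character of $\pi_1(U)$ of finite order which is non-trivial on every meridian. For a Milnor ball $B_P$ about $P\in\Sing\cC$, consider the restriction
\[
\res_P:H^1(U,\chi)\longrightarrow H^1(B_P\setminus\cC,\chi).
\]
Artal Bartolo, Cogolludo-Agust\'{\i}n and Libgober~\cite[Theorem 1]{ACL} showed that some $\res_P$ is non-zero if $H^1(U,\chi)\neq0$. We show that some $\res_P$ is almost injective.

\begin{theorem}\label{main2}
Let $s=\dim H^1(U,\chi)$ and $\ell=\max_P\rk(\res_P)$. Then
\begin{enumerate}
\item $s\le\ell+c$, that is, some $\res_P$ has a kernel of dimension at most $c$;
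\item $s\le6\ell+6$.
\end{enumerate}
\end{theorem}

In the situations considered in~\cite{CL} one obtains the following.

\begin{cor}\label{cor}\mbox{}
\begin{enumerate}
\item For every reduced curve, $\Delta_\cC$ divides $(t-1)^{r-1}(\lcm_P\Delta_{\cC,P})^{12}$. In particular, $\deg\Delta_\cC\le24$ if $\cC$ is irreducible with only nodes and cusps.
\item If $\cC$ has only nodes and ordinary triple points, then $t^2+t+1$ has exponent at most $2$ in $\Delta_\cC$. This is sharp.
\item Let $F$ be any non-constant form of degree divisible by $6$ with all $\e_i\le5$, and let $m$ be the largest multiplicity of a point of $\cC$. The Mordell-Weil group of $u^2+v^3=F(x,y,1)$ over $\CC(x,y)$ has rank at most $\min(12m,\,2m+2c)$.
\end{enumerate}
\end{cor}

For line arrangements, (2) is a theorem of Papadima and Suciu~\cite{PS}.

The proof starts from the classes $\sqrt{-1}\,\omega\wedge\bar\omega$, where $\omega$ runs through an eigenspace of holomorphic $1$-forms on the cyclic multiple plane. These classes have square zero and are orthogonal to the branch curve. Averaging over $\omega$ shows that, if $s$ exceeds $\ell$, the strict transform of $\cC$ must have very negative self-intersection. Langer's inequality~\cite{La} limits this negativity and gives the bound $6\ell+6$. The additive bound needs a sharper limit. We show that $\cC$ is, up to a part of degree $O(d/s)$, invariant under a web of degree $O(d/s)$, and we apply the Bogomolov-Sommese theorem to the foliations forming this web.

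Several of these steps have antecedents. The two identities which we average are analogous to the abelian anomaly equations used by Park and Taylor~\cite{PT} to bound the number of $U(1)$ factors in six-dimensional supergravity. The averaging is the one behind Welch's inequality~\cite{We}, and our Hermitian metric plays the role of the height pairing in~\cite{K2}. The degree count in section~\ref{sec-web} is in the spirit of the Wronskian estimates of Shidlovsky's lemma. Inequalities of Bogomolov-Miyaoka-Yau type are a standard tool for plane curves (cf.~\cite{OZ,La}), and Xie, Yu and Zheng~\cite{XYZ} recently used one to bound the orders of the monodromy eigenvalues of line arrangements.

The constant $c$ is effective but very large, and we do not compute it. We have not been able to decide whether $s\le\ell$ holds once $s$ is large, nor whether the exponent $12$ is optimal for curves with nodes and cusps.

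\subsection{Organization of the paper}
Section~\ref{sec-prel} collects preliminary material. Section~\ref{sec-classes} contains the averaging argument, and section~\ref{sec-linear} the proof of the explicit bound. The web is constructed in section~\ref{sec-web} and used in section~\ref{sec-add} to prove the additive bound. In section~\ref{sec-ex} we deduce Theorem~\ref{main} and Corollary~\ref{cor} and give examples.

\subsection{Notation}
Until section~\ref{sec-ex}, the symbols $\chi$, $s$ and $\ell$ are as in Theorem~\ref{main2}, and $s>0$. On a surface mapping to $\PP^2$, the pull-back of the class of a line is denoted by $H$. All constants implied by $O(\cdot)$ are absolute, and ``large $s$'' means that $s$ exceeds an absolute constant.

\section{Preliminaries}\label{sec-prel}

\subsection{Infinitely near points}\label{ssec-near}
We refer to~\cite{CA} for this material. Let $\Gamma$ be a reduced curve on a smooth surface. Blow up, for as long as possible, a singular point of the reduced total transform of $\Gamma$ which is not a node. Let $Q(\Gamma)$ be the set of centers, and write $q'\ge q$ if $q'$ is equal or infinitely near to $q$.

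Let $m_q$ be the multiplicity at $q$ of the strict transform of $\Gamma$, and let $\kappa_q$ be the number of exceptional curves through $q$. We call $q$ \emph{proper}, \emph{free} or \emph{satellite} when $\kappa_q$ is $0$, $1$ or $2$ respectively. Let $\val(q)$ be the number of distinct tangent lines at $q$ of the reduced total transform, and call $q$ a \emph{leaf} if $\val(q)=1$. A satellite is never a leaf.

On the final surface, let $E_q$ and $e_q$ be the strict and the total transform of the exceptional curve of $q$. The classes $e_q$ are pairwise orthogonal, $e_q^2=-1$, and $E_q$ meets the rest of the total transform of $\Gamma$ in $\val(q)$ points. Put
\[
\rho_q=\sum_{q'\in Q(\Gamma),\ q'\ge q}\max(0,\val(q')-2).
\]

\begin{lemma}\label{rho}
One has $\rho_q\le m_q+\kappa_q-1$ if $q$ is a leaf, and $\rho_q\le m_q+\kappa_q-2$ otherwise. In particular $\rho_q\le m_q$ always, and $\rho_q\le m_q-1$ if $q$ is proper, or free and not a leaf.
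\end{lemma}

\begin{proof}
Let $a_q$ be the number of branches of $\Gamma$ through $q$ plus the number of leaves $q'>q$. The curves $E_{q'}$, $q'\ge q$, form a tree, which is met by these branches and by $\kappa_q$ other exceptional curves. Summing $\val-2$ over the tree shows that $\rho_q$ equals $a_q+\kappa_q-1$ if $q$ is a leaf, and $a_q+\kappa_q-2$ otherwise.

We prove $a_q\le m_q$ by descending induction. After blowing up $q$, the number $m_q$ is the sum of the intersection multiplicities $I_z$ of the strict transform with the new exceptional curve. A point $z\notin Q(\Gamma)$ of this intersection contributes $1$ to $a_q$. A point $z\in Q(\Gamma)$ contributes $a_z\le m_z\le I_z$ if it is not a leaf, and $a_z+1\le m_z+1\le I_z$ if it is one.
\end{proof}

Let $P\in Q(\Gamma)$ be proper, with Milnor number $\mu_P$. By the proximity equalities, the multiplicities of the satellites over $P$ add up to $m_P$ minus the number of branches at $P$. Milnor's formula therefore gives
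\begin{equation}\label{milnor}
\mu_P+m_P-1=\sum_{q\ge P,\ \kappa_q\le1}m_q(m_q-1)+\sum_{q\ge P,\ \kappa_q=2}m_q^2 .
\end{equation}
For a plane curve of degree $n$, Pl\"ucker's formula bounds the sum of the left hand sides by $n(n-1)$. A point of $Q(\Gamma)$ with $m_q=1$ is a satellite or is immediately followed by one, so in this case $\#Q(\Gamma)\le2n^2$.

\subsection{Cyclic multiple planes}
Let $X\to\PP^2$ be the blow-up of $Q(\cC)$. Let $V$ be an equivariant resolution of the cyclic cover of $X$ defined by $\ker\chi$, and let $D_j$ be the components of the preimage of $\cC$ in $V$. Consider the exact sequence
\[
0\to H^1(V,\CC)\to H^1\bigl(V\setminus\textstyle\bigcup D_j,\CC\bigr)\to\bigoplus\CC D_j\to H^2(V,\CC).
\]
A curve $D_j$ which dominates a component of $\cC$ has a non-trivial stabilizer, so it does not occur in the $\chi$-eigenspace of the third term. The other $D_j$ are contracted in $\PP^2$, so their classes are independent. Hence
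\begin{equation}\label{hodge}
H^1(U,\chi)=H^1(V,\CC)_\chi=W\oplus\overline{W'},
\end{equation}
where $W$ and $W'$ are the eigenspaces of $H^0(V,\Omega^1_V)$ for $\chi$ and $\bar\chi$. Removing a divisor from a complex manifold induces an injection on $H^1$. Therefore
\begin{equation}\label{kernel}
\text{a class in $\ker(\res_P)$ vanishes on every curve of $V$ lying over $P$.}
\end{equation}

\subsection{Orbifold Euler numbers}
Let $D=\sum a_iD_i$ be a $\QQ$-divisor with $0\le a_i\le1$ on a smooth projective surface $S$, and assume that $(S,D)$ is log canonical. Langer~\cite{La} attaches to each singular point $x$ of the support of $D$ a local analytic invariant $\eorb(x)$ with the following properties.
\begin{enumerate}
\item[(L1)] If a multiple of $K_S+D$ is effective, then (Theorem 0.1, Definition 3.4)
\[
\tfrac13(K_S+D)^2\le \etop(S\setminus D)+\sum_i(1-a_i)\etop(D_i\setminus\Sing D)+\sum_x\eorb(x).
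\]
\item[(L2)] One has $\eorb(x)\le(1-\frac12{\rm mult}_xD)^2$ (property (0.2.3)), and $\eorb(x)=0$ at a node one of whose branches has coefficient $1$ (Lemma 3.3).
\item[(L3)] If $f:(S',D',x')\to(S,D,x)$ is a finite map of germs of such pairs with $K_{S'}+D'=f^*(K_S+D)$, then $\eorb(x')=\deg f\cdot\eorb(x)$ (Lemma 7.1).
\end{enumerate}

\subsection{Foliations}
We use the basic facts in~\cite[Chapters 1 and 2]{Br}. Let $\cF$ be a foliation with isolated singularities on a smooth projective surface $S$. Let $N$ be its normal bundle, so that its tangent bundle has class $-K_S-N$. The sum of the Milnor numbers of its singular points is
\begin{equation}\label{mu}
\mu(\cF)=\etop(S)+N\cdot(N+K_S)\ge0 .
\end{equation}
A singular point is \emph{elementary} if the linear part of a generating vector field has a non-zero eigenvalue. Blowing up a regular or an elementary point creates only elementary singular points. The usual proof of Seidenberg's theorem gives the following count.

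\begin{lemma}\label{seid}
After at most $3\mu(\cF)$ blow-ups all singular points are elementary.
\end{lemma}

\begin{proof}
We show that at most three blow-ups decrease the sum of the Milnor numbers of the non-elementary points. A blow-up changes $\mu(\cF)$ by $1+l-l^2$, where $l$ is the order of vanishing of the pulled-back defining $1$-form along the exceptional curve. If the linear part is zero, then $l\ge2$ and one blow-up suffices.

Otherwise the vector field is $(y+A)\partial_x+B\partial_y$ with $A,B$ of order at least $2$. If $x^2$ occurs in $B$, the lowest order part for the weights $(2,3)$ is the Hamiltonian field of a cusp, and the three blow-ups resolving this cusp leave only non-degenerate points. If $x^2$ does not occur, the first blow-up has $l=1$ and produces one singular point, with zero linear part. After blowing up that point, $\mu(\cF)$ is at most its initial value, and the intersection of the two exceptional curves is an elementary singular point, with eigenvalues $-1$ and $2$.
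\end{proof}

\section{Holomorphic $1$-forms and the Hodge index theorem}\label{sec-classes}

\subsection{The classes $\Xi(\omega)$}
Let $Y\to\PP^2$ be a generically finite morphism from a smooth projective surface. The pull-back of $\chi$ defines a normal cyclic cover $f:Y'\to Y$, whose reduced branch divisor we call the \emph{branch curve of $\chi$ on $Y$}. We call $Y$ \emph{admissible} if this curve has normal crossings. The surface $X$ is admissible, and any two admissible surfaces are dominated by a third.

If $Y$ is admissible, $Y'$ has only quotient singularities, so the rational map $Y'\dashrightarrow\Alb(V)$ is a morphism. For $\omega$ in $W$ or $W'$, the pull-back to $Y'$ of the class of $\sqrt{-1}\,\omega\wedge\bar\omega$ is invariant under the covering group. It is therefore $f^*\Xi(\omega)$ for a unique $\Xi(\omega)\in H^2(Y,\RR)$. These classes are compatible with pull-back between admissible surfaces. For every divisor class $e$, the function $n_e(\omega)=\Xi(\omega)\cdot e$ is a Hermitian form on $W$. Let $r_e$ be its rank.

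\begin{lemma}\label{xi}\mbox{}
\begin{enumerate}
\item $\Xi(\omega)\cdot H>0$ if $\omega\ne0$, and $\Xi(\omega)\cdot\Xi(\omega')=0$ if $\omega\wedge\omega'=0$ on $V$. In particular $\Xi(\omega)^2=0$.
\item $\Xi(\omega)\cdot E=0$ for each component $E$ of the branch curve.
\item $\Xi(\omega)$ is a linear combination of $H$ and of curves contracted in $\PP^2$. If $e$ is a linear combination of curves contracted to one point, then $r_e\le\ell$.
\item Let $\Gamma$ be the branch curve of $\chi$ on a surface $S$, and let $Y$ be the blow-up of $Q(\Gamma)$. Then $r_{e_q}\le\rho_q$ for $q\in Q(\Gamma)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For an irreducible curve $E$, the number $\Xi(\omega)\cdot E$ is a positive multiple of the squared $L^2$-norm of $\omega$ on the normalization of $f^{-1}(E)$. Similarly $\Xi(\omega)\cdot\Xi(\omega')$ is a multiple of the squared norm of $\omega\wedge\omega'$. This gives (1). In (2), some covering transformation fixes $f^{-1}(E)$ pointwise and multiplies $\omega$ by a scalar different from $1$, so $\omega$ restricts to zero.

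On $X$ the first assertion of (3) is clear. By~\eqref{kernel}, the subspace $W\cap\ker(\res_P)$, of codimension at most $\ell$, lies in the radical of the semi-definite form $n_E$ for every curve $E$ over $P$. This gives the second assertion on $X$. For general $Y$, pull back to a blow-up of $Y$ dominating $X$ and use the projection formula.

Finally, $e_q$ is a combination of the rational curves $E_{q'}$, $q'\ge q$. If $E_{q'}$ is not in the branch curve, then $f^{-1}(E_{q'})$ is a cyclic cover of $\PP^1$ branched over at most $\val(q')$ points. Each eigenspace of its holomorphic $1$-forms has dimension at most $\max(0,\val(q')-2)$. Together with (2), this gives (4).
\end{proof}

The vanishing of $\omega\wedge\omega'$ in the next proof goes back to de Franchis and Comessatti (cf.~\cite{CC}).

\begin{lemma}\label{mixed}
If $W\ne0$ and $W'\ne0$, then $s=\ell$.
\end{lemma}

\begin{proof}
For $\omega\in W$ and $\omega'\in W'$, the holomorphic $2$-form $\omega\wedge\omega'$ is invariant, hence zero because $X$ is rational. By Lemma~\ref{xi}(1) and the Hodge index theorem, the classes $\Xi(\omega)$ on $X$, for all non-zero $\omega\in W\cup W'$, are positive multiples of one class of square zero. This class is not a multiple of $H$, so it has non-zero degree on an exceptional curve $E$, lying over some $P$. Then $W\oplus\overline{W'}$ injects into $H^1$ of the normalization of the preimage of $E$, and $\res_P$ is injective by~\eqref{kernel}.
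\end{proof}

Replacing $\chi$ by $\bar\chi$ if necessary, \emph{we assume from now on that $s=\dim W$.}

\subsection{Averaging}\label{ssec-av}
Let $Y$ be admissible, and let $R$ be a divisor supported on the branch curve with $R\cdot H>0$. Put $d_R^2=(R\cdot H)^2/H^2$, and define a Hermitian metric on $W$ by $\Xi(\omega)\cdot H=(R\cdot H)\|\omega\|^2$.

The space $H^\perp\subset\NS(Y)_\RR$ is negative definite. Choose an orthogonal basis $\{e\}$ of it with $e^2=-1$, such that each $e$ is either a combination of curves contracted to one point or orthogonal to all contracted curves. By Lemma~\ref{xi}(3), $r_e\le\ell$ for all $e$. In the situation of Lemma~\ref{xi}(4) we include the classes $e_q$ in the basis and use $q$ as an index in place of $e_q$.

Put $m_e=R\cdot e$. If $\|\omega\|=1$, then $\Xi(\omega)-R\in H^\perp$, and the equalities $\Xi(\omega)^2=\Xi(\omega)\cdot R=0$ give
\[
\sum_e n_e(\omega)^2=d_R^2,\qquad\sum_e(n_e(\omega)-m_e)^2=-R^2 .
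\]
In particular $\ell\ge1$. Let $\nu_e$ and $v_e$ be the mean and the variance of $n_e$ on the unit sphere of $W$. Then
\begin{equation}\label{moments}
\sum_e(\nu_e^2+v_e)=d_R^2,\qquad\sum_e\bigl(v_e+(\nu_e-m_e)^2\bigr)=-R^2 .
\end{equation}
A Hermitian form with eigenvalues $a_i$ has mean $\sum a_i/s$, and its square has mean $\bigl((\sum a_i)^2+\sum a_i^2\bigr)/(s(s+1))$. If the rank is $r\ge1$, then $\sum a_i^2\ge(\sum a_i)^2/r$. Hence
\begin{equation}\label{var}
v_e\ge\lambda(r_e)\,\nu_e^2\quad\text{if }r_e\ge1,\qquad\text{where }\lambda(r)=\frac{s-r}{r(s+1)} .
\end{equation}
If $r_e=0$, then $\nu_e=v_e=0$. We shall often combine~\eqref{var} with the inequality
\begin{equation}\label{elem}
a\nu^2+(\nu-m)^2\ge\frac a{1+a}\,m^2\qquad(a\ge0).
\end{equation}
If $\Theta$ is the mean of $\Xi(\omega)$, then $\Theta^2=d_R^2-\sum\nu_e^2=\sum v_e$. Thus the number
\begin{equation}\label{tau}
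\tau=\frac{1}{d_R^2}\sum_ev_e=\frac{\Theta^2\,H^2}{(\Theta\cdot H)^2}
\end{equation}
depends neither on $Y$ nor on $R$.

\begin{prop}\label{welch}
On $X$, with $q$ running through $Q(\cC)$, one has
\[
\frac s{s+1}\,d^2\le\sum_q\frac{r_q}{r_q+1}\,m_q^2\qquad\text{and}\qquad\tau d^2\le\sum_{r_q\ge1}m_q .
\]
\end{prop}

\begin{proof}
Take for $R$ the strict transform of $\cC$. The $e_q$ form a basis of $H^\perp$, and $-R^2=\sum m_q^2-d^2$. By~\eqref{var} and~\eqref{elem}, the term of index $q$ in the second sum of~\eqref{moments} is at least $\frac{s-r_q}{s(r_q+1)}m_q^2$. Rearranging gives the first inequality. The points with $r_q=0$ contribute $m_q^2$ to both sides of that identity, so $\sum v_q\le\sum_{r_q\ge1}m_q^2-d^2$. The second inequality follows, since $\sum m_q(m_q-1)\le d^2$.
\end{proof}

\section{An explicit bound}\label{sec-linear}

The main result of this section is an inequality for the singularities of an arbitrary plane curve. Consider the increasing function
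\[
\phi(r)=\frac r{r+1}\Bigl(1+\frac1{6r+7}\Bigr)=1-\frac{5r+7}{(r+1)(6r+7)} .
\]

\begin{prop}\label{bmy}
Every reduced plane curve $\cC$ of degree $d$ satisfies
\[
\sum_{q\in Q(\cC)}\phi(\rho_q)\,m_q^2<d^2 .
\]
\end{prop}

\begin{proof}
\emph{Step 1: the global inequality.} Let $D$ be the sum of three general lines, of the reduced exceptional divisor, and of $\frac13$ times the strict transform of $\cC$. Starting from $\PP^2$, blow up points where the pair with boundary $D$ is not log canonical, until there are none. The centers form a subset $Q'$ of $Q=Q(\cC)$. On the resulting surface
\[
K+D=\frac d3H+\sum_{q\in Q'}\Bigl(2-\kappa_q-\frac{m_q}3\Bigr)e_q ,
\]
and a multiple of this class is effective because $K+3H$ is. In the complement of the three lines, $U$ has Euler number $d^2-\sum\mu_P$, and the smooth part of $\cC$ has Euler number $-d^2+\sum(\mu_P-1)$. Thus (L1) reads
\[
\sum_P(\mu_P+2)-\sum_{q\in Q'}\Bigl(2-\kappa_q-\frac{m_q}3\Bigr)^2-3\sum_x\eorb(x)\le\frac89d^2 .
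\]
By (L2), the nodes of $\cC$ contribute positively to the left hand side, and the other nodes of $D$ have $\eorb=0$. The remaining points $x$ are the minimal elements of $Q\setminus Q'$. Put $l_q=(2-\kappa_q-m_q/3)^2$ for $q\in Q'$, $l_q=3\eorb(q)$ for $q$ minimal in $Q\setminus Q'$, and $l_q=0$ otherwise. By (L2),
\begin{equation}\label{loss}
l_q\le\Bigl(2-\kappa_q-\frac{m_q}3\Bigr)^2\ \text{ for all }q,\qquad l_q\le\frac34\Bigl(2-\kappa_q-\frac{m_q}3\Bigr)^2\ \text{ for }q\notin Q'.
\end{equation}
Let $b_q$ be $m_q^2-2m_q+3$, $m_q^2-m_q$ or $m_q^2$ when $q$ is proper, free or satellite respectively. Using~\eqref{milnor}, we obtain $\sum_Q(b_q-l_q)\le\frac89d^2$.

Put $\psi=\frac89\phi$, so that $\psi(1)=\frac{56}{117}$ and $\psi(2)=\frac{320}{513}$, and call
\[
x_q=b_q-l_q-\psi(\rho_q)m_q^2
\]
the \emph{surplus} of $q$. It suffices to show that $\sum_{q\ge P}x_q>0$ for each proper $P\in Q$. We use Lemma~\ref{rho} and~\eqref{loss} throughout.

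\emph{Step 2: satellites.} A satellite of multiplicity $m$ has surplus at least
\[
g(m)=\Bigl(\frac89-\psi(m)\Bigr)m^2=\frac{8m^2(5m+7)}{9(m+1)(6m+7)}>\frac25m .
\]
Note also that $g(2)>1$, and that $g(m)\ge\frac53$ for $m\ge3$.

\emph{Step 3: free points.} The \emph{block} of a free point $q\in Q$ consists of $q$ and the satellites whose last non-satellite predecessor is $q$. We show that every block has positive total surplus. Let $m=m_q$, and let $I\ge2$ be the intersection multiplicity at $q$ of the strict transform with the exceptional curve. If $I\le3$, then $q\notin Q'$ by inversion of adjunction.

Suppose that $q$ is not a leaf. Then $m\ge2$, $\rho_q\le m-1$, and
\begin{equation}\label{nonleaf}
x_q\ge\frac19\Bigl(5m-9-\frac{8m(m-1)}{6m+1}\Bigr)>\frac{11m-23}{27}.
\end{equation}
This is positive for $m\ge3$. If $m=2$ and $I\ge3$, the block contains a satellite, and $\frac25>\frac1{27}$. If $m=I=2$, then $x_q\ge2-\frac1{12}-4\psi(1)=\frac1{468}$.

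Suppose that $q$ is a leaf. Then $x_q\ge g(m)-\frac m3-1$. The points of the curve proximate to $q$ are satellites in its block, and their multiplicities add up to $m$. So the block has surplus greater than
\begin{equation}\label{leaf}
g(m)+\frac m{15}-1 ,
\end{equation}
which is positive for $m\ge2$. If $m=1$, the block consists of $q$ and $I-1$ satellites of multiplicity $1$. For $I\ge4$ its surplus exceeds $\frac85-\frac43$. For $I\le3$ it is at least $\frac{61}{117}I-1-l_q$. This is positive for $I=3$, since $l_q\le\frac13$. For $I=2$, if $l_q\neq0$, the boundary at $q$ is $\{x=0\}+\frac13\{x=y^2\}$ in suitable coordinates. The map $(x,y^2)$ relates it, as in (L3), to three concurrent lines with coefficients $1,\frac12,\frac13$. Hence $l_q\le3\cdot2\cdot(\frac1{12})^2=\frac1{24}<\frac5{117}$, and the surplus is again positive.

\emph{Step 4: proper points.} Let $m=m_P$. If $m\le3$, then $P\notin Q'$.

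If $m=2$, the germ is $y^2=x^n$ with $n\ge3$. Here $\rho_q=1$ for all $q\ge P$, and $\sum m_q^2=2n$, $\sum b_q=n+1$. The map $(x^n,y^2)$ relates the boundary to three concurrent lines with coefficients $1-\frac1n,\frac12,\frac13$. By (L2) and (L3),
\[
l_P\le\frac{(n+6)^2}{24n}=1+\frac{(n-6)^2}{24n}\le1+\frac n{24}.
\]
The total surplus is thus at least $(\frac{23}{24}-\frac{112}{117})n>0$.

If $m\ge3$ and $\rho_P\le m-2$, we use $b_P-l_P\ge\frac89m^2-\frac23m-1$ and obtain
\[
x_P>\frac{20m^2}{27(m-1)}-\frac23m-1=\frac{2m^2-9m+27}{27(m-1)}>0 .
\]

There remains the case $m\ge3$, $\rho_P=m-1$. Then $P$ is a leaf, and its unique successor $q$ has $I=m$ and $\rho_q=m-1$. So either $q$ is not a leaf and $m_q=m$, or $q$ is a leaf and $m_q=m-1$. For $m\ge4$ one has $x_P>\frac{2m-23}{27}\ge-\frac59$, while the block of $q$ has surplus greater than $\frac79$ by~\eqref{nonleaf} or~\eqref{leaf}. For $m=3$ one has $x_P\ge6-\frac34-9\psi(2)>-\frac{10}{27}$. If $q$ is not a leaf, then $x_q>\frac{10}{27}$ by~\eqref{nonleaf}. If $q$ is a leaf, its block has multiplicities $2,1,1$ and $l$ vanishes on it, so its surplus is at least $4-4\psi(2)-2\psi(1)>\frac12$.
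\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}(2)]
By Lemma~\ref{xi}, $r_q\le\min(\ell,\rho_q)$. Propositions~\ref{welch} and~\ref{bmy} give $\frac s{s+1}\bigl(1+\frac1{6\ell+7}\bigr)<1$, that is, $s<6\ell+7$.
\end{proof}

\begin{cor}\label{tausmall}
One has $\tau\le26/s$.
\end{cor}

\begin{proof}
The same two propositions give $\sum\frac{r_q}{(r_q+1)(6r_q+7)}m_q^2<\frac{d^2}{s+1}$. Since $m_q\ge r_q$, each term with $r_q\ge1$ is at least $m_q/26$. Now use the second inequality of Proposition~\ref{welch}.
\end{proof}

\section{A web leaving the curve invariant}\label{sec-web}

Fix a general line at infinity and general affine coordinates $x,y$. There are unique $\beta_i\in(0,1)\cap\QQ$ such that, for $G=\prod F_i(x,y,1)^{\beta_i}$ and $\omega\in W$, the form $\omega/G$ is rational on $\PP^2$. The number $k=\sum\beta_i\deg F_i$ is a positive integer, because $\chi$ is unramified at infinity.

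\begin{prop}\label{web}
Assume that $k\ge d/13$ and that $s$ is large. There is a non-zero polynomial $\sigma(x,y;\xi_1,\xi_2)$, homogeneous of degree $w$ in $(\xi_1,\xi_2)$ with $1\le w\le24$, and of degree $O(d/s)$ in $(x,y)$, with the following property. The union $\cC''$ of the components $\cC_i$ on which $\sigma(x,y;\partial_xF_i,\partial_yF_i)$ does not vanish identically has degree $O(d/s)$.
\end{prop}

\subsection{A differential module}
Let $\cK$ be an algebraic closure of $\CC(y)$, and let $\partial$ stand for either of the derivations $\partial_x,\partial_y$ of $\cK(x)$. Up to a constant, $G=\prod_{t\in T}(x-t)^{\beta_t}$, where $T\subset\cK$ has $d$ elements and $0<\beta_t<1$. Let $\omega_1,\dots,\omega_s$ be a basis of $W$, and put $\alpha_i=\omega_i/G$.

Since $\omega_i$ is holomorphic on $V$, the function $\alpha_i(\partial)\in\cK(x)$ has at most simple poles, all in $T$. Its degree in $x$ is less than $-k$, because the vector field $\partial$ vanishes on the line at infinity. On $M=\cK(x)^{1+s}$ define
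\[
\nabla_\partial(a,R_1,\dots,R_s)=\bigl(\partial a-a\,\partial\log G,\ \partial R_1+a\,\alpha_1(\partial),\dots,\partial R_s+a\,\alpha_s(\partial)\bigr).
\]
The two operators $\nabla_x,\nabla_y$ commute, since the $\omega_i$ are closed.

For $t\in T$, the equation $\partial u+u\,\partial\log G=\alpha_i(\partial)$ with $\partial=\partial_x$ has a solution $u_{i,t}\in\cK[[x-t]]$, found term by term. As $\beta_t$ is not an integer, the homogeneous equation has no non-zero solution in $\cK((x-t))$. The series $u_{i,t}$ also solves the equation with $\partial=\partial_y$, since by closedness of $\omega_i$ the difference of the two sides solves that homogeneous equation. It follows that the maps $(a,R)\mapsto au_{i,t}+R_i$ transform $\nabla_\partial$ into $\partial$.

\begin{lemma}\label{indep}\mbox{}
\begin{enumerate}
\item The series $1,u_{1,t},\dots,u_{s,t}$ are linearly independent over $\cK(x)$.
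\item The element $z=(1,0,\dots,0)$ and its derivatives span $M$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take a relation $\sum P_iu_{i,t}=R$ over $\cK(x)$ with the least possible number of non-zero $P_i$, one of them equal to $1$. Applying $\partial+\partial\log G$ gives a shorter relation. So the $P_i$ lie in $\CC$, and the non-zero form $\alpha=\sum P_i\alpha_i$ satisfies $\alpha(\partial)=\partial R+R\,\partial\log G$. A finite pole of $R$ would give a multiple pole of $\alpha(\partial_x)$. Hence $R$ is a non-zero polynomial in $x$, and $\alpha(\partial_x)$ has degree $\deg R-1\ge-k$, a contradiction.

(2) The span contains $(0,\alpha_1(\partial),\dots,\alpha_s(\partial))$. Its intersection with $\{a=0\}$ is stable under coordinatewise differentiation, so it is defined by linear equations over $\CC$. There are no non-trivial such equations, because the $\alpha_i$ are independent over $\CC$.
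\end{proof}

Let $M_j$ be the span of the derivatives of $z$ of order at most $j$, and put $h_j=\dim M_j/M_{j-1}$. The graded module $\bigoplus M_j/M_{j-1}$ is a quotient of $\cK(x)[\xi_1,\xi_2]$, with $\xi_1,\xi_2$ acting as $\nabla_x,\nabla_y$. Let $n\le s$ be the largest index with $M_n\ne M$. All of this is defined over $\CC(x,y)$ and is unaffected by linear changes of $x,y$.

\subsection{A count of degrees}
Define a subsheaf $\cM$ of the constant sheaf $M$ on $\PP^1_\cK$ by the following conditions on $(a,R)$:
\begin{itemize}
\item at a finite point outside $T$, the functions $a$ and $R_i$ are regular;
\item at $t\in T$, one has $au_{i,t}+R_i\in\cK[[x-t]]$ for all $i$;
\item at infinity, $\deg a\le k$ and $\deg R_i\le0$.
\end{itemize}
The sheaf $\cM$ is stable under $\nabla_x$ and $\nabla_y$. It contains a copy of $\cO(k)$ spanned by $z$, and its subsheaf $\{a=0\}$ is $\cO^s$.

For $j\le n$ put $\cM_j=\cM\cap M_j$. Some non-zero linear form $Pa+\sum P_iR_i$ with polynomial coefficients vanishes on $M_j$. Hence $a(P-\sum P_iu_{i,t})$ is regular at $t$ for every local section of $\cM_j$. By Lemma~\ref{indep}(1), the order of the pole of $a$ at $t$ has a finite maximum $p_j(t)\ge0$ on $\cM_j$. So $\cM_j$ is a vector bundle. Since the kernel of $a$ on it is a subsheaf of $\cO^s$,
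\begin{equation}\label{degM}
\deg\cM_j\le k+\sum_tp_j(t),\qquad\text{with equality for }j=0 .
\end{equation}

If $a$ has a pole of order $p\ge0$ at $t$, then $\nabla_\partial$ multiplies its leading term by
\begin{equation}\label{lead}
-(p+\beta_t)\,\frac{\partial(x-t)}{x-t}.
\end{equation}
In particular all terms of the sum $\eta_j=\sum_t\bigl(p_j(t)-p_{j-1}(t)-1\bigr)$ are non-negative.

Let $\cG_j=\cM_j/\cM_{j-1}$, a vector bundle of rank $h_j$. For $j\ge1$ let $\cG'_j\subset\cG_j$ be the image of the $\cO$-linear map $(\nabla_x,\nabla_y):\cG_{j-1}^{\oplus2}\to\cG_j$, and put $g_j=\deg\cG_j'$. The bundle $\cG'_j$ has rank $h_j$ and is generically spanned by images of $\cO(k)$, so $g_j\ge h_jk$. Comparing the poles of $a$ shows that $\cG_j/\cG'_j$ has length at least $\eta_j$, that is,
\begin{equation}\label{colength}
\deg\cG_j\ge g_j+\eta_j .
\end{equation}
Summing over $j$ and using~\eqref{degM}, we obtain
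\begin{equation}\label{count}
k\sum_{j=1}^ih_j\le\sum_{j=1}^ig_j\le id\qquad(i\le n).
\end{equation}

\begin{proof}[Proof of Proposition~\ref{web}]
Since $s$ is large, $n\ge24$. By~\eqref{count}, $h_1+\dots+h_{24}\le312$, which is less than $2+3+\dots+25=324$. So some non-zero form of degree $24$ in $\xi_1,\xi_2$ annihilates $\bigoplus M_j/M_{j-1}$. In general coordinates it is not divisible by $\xi_1$, and then $\nabla_x:M_j/M_{j-1}\to M_{j+1}/M_j$ is surjective for $j\ge23$. Thus $h_j\le24$ for all $j$, the sequence $h_j$ is non-increasing for $j\ge23$, and $s+1\le24(n+2)$. Consequently there is an interval $J\subset[24,n]$ of at least $s/600$ integers on which $h_j$ has a constant value $w$, with $1\le w\le24$.

For $j,j+1\in J$ the map $\nabla_x$ above is bijective. Consider
\[
\det\bigl(\xi_2\nabla_x-\xi_1\nabla_y:\ M_j/M_{j-1}\to M_{j+1}/M_j\bigr).
\]
Up to a scalar, this binary form does not depend on $j$, because $\nabla_x$ and $\nabla_y$ commute. Let $\sigma$ be its multiple with coprime coefficients in $\CC[x,y]$. The construction is compatible with linear changes of coordinates, so we may assume that the total degree $\deg\sigma$ in $(x,y)$ equals the degree in $x$. The coefficients of the determinant are sections of $\det\cG'_{j+1}\otimes\det\cG_j^{-1}$. With~\eqref{colength}, this gives
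\begin{equation}\label{growth}
g_{j+1}-g_j\ge\deg\sigma+\eta_j\qquad(j,j+1\in J).
\end{equation}

Let $j,j+w+1\in J$. By the Cayley-Hamilton theorem, $\sigma(x,y;\nabla_x,\nabla_y)$ maps $M_j$ into $M_{j+w-1}$. If $t\in T$ belongs to $\cC''$, then by~\eqref{lead} this operator raises the order of a pole of $a$ at $t$ by exactly $w$. Hence $p_{j+w-1}(t)\ge p_j(t)+w$, and $p_{j+w}(t)\ge p_j(t)+w+1$. It follows that $\eta_{j+1}+\dots+\eta_{j+w}\ge\deg\cC''$, and~\eqref{growth} yields
\[
g_{j+w+1}-g_{j+1}\ge\deg\sigma+\deg\cC''.
\]
All $g_j$ are positive, so $\sum_{j\in J}g_j$ is at least a positive absolute constant times $s^2(\deg\sigma+\deg\cC'')$. By~\eqref{count} this sum is at most $sd$.
\end{proof}

\section{Invariant curves and the additive bound}\label{sec-add}

\subsection{Self-intersection of an invariant curve}
Let $\Gamma$ be a reduced curve on a smooth surface, and let $q$ be a point of the surface or an infinitely near point. Put $\theta_q(\Gamma)=1$ if $q$ is a proper point of $\Gamma$, or if $q$ is free and some branch of the strict transform at $q$ is not tangent to the exceptional curve. Put $\theta_q(\Gamma)=0$ otherwise, and
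\[
\Sigma(\Gamma)=\sum_q\bigl(m_q(\Gamma)^2-\theta_q(\Gamma)\bigr).
\]
The sum is over all $q$. Its terms are non-negative and almost all zero, and a node contributes $3$.

\begin{prop}\label{fol}
Let $\cF$ be a foliation with normal bundle $N$ and only elementary singular points on a smooth projective surface $S$, and let $H$ be a nef and big divisor. Every reduced $\cF$-invariant curve $\Gamma$ satisfies
\[
\Sigma(\Gamma)-\Gamma^2\le-N^2+(N\cdot H)^2+10\mu(\cF).
\]
\end{prop}

\begin{proof}
Let $Z$ be the set of singular points of $\Gamma$ other than nodes. At an elementary point whose eigenvalues do not have a positive rational ratio, the formal separatrices form a node. By the Poincar\'e-Dulac theorem, a point with positive rational ratio is linearizable or has a single, smooth, separatrix. So near $P\in Z$ the foliation is generated by $ax\partial_x+by\partial_y$, with coprime integers $0<a\le b$. There $\Gamma$ has an equation $f$ which is a product of at least one binomial $y^a-c_jx^b$, $c_j\ne0$, and possibly of $x$ and $y$. Let $\gamma$ be the degree of $f$ for the weights $(a,b)$. The numbers $a,b,\gamma$ depend on $P$. Put $A=\Gamma-N$.

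On the normalization of $\Gamma$, the foliation gives a map from the line bundle of class $-K_S-N$ to the tangent bundle. By adjunction, $-A\cdot\Gamma$ equals the number of zeros of this map minus twice the sum of the $\delta$-invariants of $\Gamma$. At $P\in Z$ each branch carries a simple zero, so $P$ contributes $1-\mu_P=-\gamma(\gamma-a-b)/(ab)$. At any other point there are at most two branches, both smooth, and the order of the zero on each is at most the Milnor number of $\cF$. Hence
\begin{equation}\label{gsv}
A\cdot\Gamma\ge\sum_{P\in Z}\frac{\gamma(\gamma-a-b)}{ab}-2\mu(\cF).
\end{equation}

Next we claim that
\begin{equation}\label{bog}
A^2\le\sum_{P\in Z}\frac{(\gamma-a-b)^2}{ab}+(N\cdot H)^2 .
\end{equation}
If $A\cdot H\le0$, then $|A\cdot H|\le N\cdot H$, and this follows from the Hodge index theorem. Suppose that $A\cdot H>0$. Let $\pi:S'\to S$ be the $(a,b)$-weighted blow-up at each $P\in Z$, followed by the minimal resolution. The reduced total transform $D$ of $\Gamma$ has normal crossings. Let $G_P$ be the pull-back to $S'$ of the exceptional curve of the weighted blow-up, so that $G_P^2=-1/(ab)$.

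Away from $Z$, invariance of $\Gamma$ gives an inclusion $\cO(A)\subset\Omega^1_S(\log\Gamma)$. Near $P\in Z$ it takes a generator to $\frac{xy}f\bigl(b\frac{dx}x-a\frac{dy}y\bigr)$. So $\cO(\pi^*A-\sum B_P)\subset\Omega^1_{S'}(\log D)$, where $B_P$ here denotes the exceptional part of the divisor of $f/(xy)$. On the weighted blow-up, the binomial branches avoid the singular points, and the two axes have non-positive coefficients in this divisor. Therefore $B_P\le(\gamma-a-b)G_P$. By the Bogomolov-Sommese theorem (cf.~\cite[Corollary 6.9]{EV}), an invertible subsheaf of $\Omega^1_{S'}(\log D)$ is not big. Hence $\pi^*A-\sum(\gamma-a-b)G_P$ is not big. It has positive degree on $H$, so its square is at most zero. This proves~\eqref{bog}.

Since $\Gamma^2=N^2-A^2+2A\cdot\Gamma$, inequalities~\eqref{gsv} and~\eqref{bog} give
\begin{equation}\label{gamma2}
\sum_{P\in Z}\frac{\gamma^2-(a+b)^2}{ab}\le\Gamma^2-N^2+(N\cdot H)^2+4\mu(\cF).
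\end{equation}

It remains to compare the left hand side with $\Sigma(\Gamma)$. Over $P\in Z$, the map $\pi$ is the sequence of point blow-ups given by Euclid's algorithm for $(a,b)$, and only its centers contribute to $\Sigma(\Gamma)$. Exactly $\lceil b/a\rceil$ of them are not satellites, and all of these except possibly the last have $\theta_q=1$. For two branches of weighted degrees $\gamma_1,\gamma_2$, possibly equal, the sum over the centers of the products of their multiplicities is $\gamma_1\gamma_2/(ab)$, by Noether's formula. The only exception is an axis paired with itself, where the sum is rounded up to $\lceil a/b\rceil$ or $\lceil b/a\rceil$. So $\sum m_q^2\le\gamma^2/(ab)+2$. As $(a+b)^2/(ab)\le b/a+3$, the point $P$ contributes at most $\frac{\gamma^2-(a+b)^2}{ab}+6$ to $\Sigma(\Gamma)$. Finally, $\Gamma$ has at most $\mu(\cF)$ singular points, and the proposition follows from~\eqref{gamma2}.
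\end{proof}

\subsection{Splitting the web}
Put $\delta=d/s$. Since $\pi_1(U)$ is generated by $d$ elements, $\delta\ge1$.

\begin{prop}\label{model}
Under the assumptions of Proposition~\ref{web}, there is a smooth projective surface $S$, generically finite over $\PP^2$, on which the branch curve of $\chi$ decomposes as $\Gamma=\Gamma_0+\dots+\Gamma_w$, with $w\le24$ and
\[
\Sigma(\Gamma_i)-\Gamma_i^2\le O(\delta^2)\quad\text{for all }i,\qquad\frac{(\Gamma\cdot H)^2}{H^2}\ge\frac{d^2}4 .
\]
\end{prop}

\begin{proof}
We may assume that $\sigma$ is square-free and that its coefficient $\sigma_0$ of $\xi_1^w$ is not zero. Write $\sigma=\sigma_0\prod_{i=1}^w(\xi_1-f_i\xi_2)$ over its splitting field, which has degree at most $24!$ over $\CC(x,y)$. Let $B\subset\PP^2$ be the union of $\cC''$, the line at infinity, and the zero sets of $\sigma_0$ and of the discriminant of $\sigma$. Then $\deg B=O(\delta)$, and the splitting field is unramified outside $B$.

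Blow up the $O(\delta^2)$ points of $Q(B)$ (cf.~section~\ref{ssec-near}), normalize in the splitting field, and resolve the resulting cyclic quotient singularities. They have bounded order, and there are $O(\delta^2)$ of them. We obtain a smooth surface $S$ on which the preimage of $B$ has normal crossings and $O(\delta^2)$ components. By additivity, $\etop(S)\le O(\delta^2)$. By Hurwitz's formula, the preimage of a general line has genus $O(\delta)$, and this genus bounds the irregularity of $S$. With Noether's formula we get
\begin{equation}\label{size}
b_2(S)=O(\delta^2),\qquad|K_S\cdot H|=O(\delta),\qquad K_S^2\ge-O(\delta^2).
\end{equation}
These estimates survive $O(\delta^2)$ further blow-ups.

By the Hodge index theorem, $\|D\|^2=2(D\cdot H)^2/H^2-D^2$ defines a Euclidean norm on $\NS(S)_\RR$, with $|D\cdot D'|\le\|D\|\|D'\|$. By~\eqref{size}, $\|K_S\|=O(\delta)$. Consequently
\begin{equation}\label{principle}
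|D\cdot H|=O(\delta)\ \text{ and }\ D\cdot(D+K_S)\ge-O(\delta^2)\quad\Longrightarrow\quad\|D\|=O(\delta),
\end{equation}
since the hypotheses give $\|D\|^2\le O(\delta^2)+\|D\|\|K_S\|$.

Let $\cF_i$ be the foliation on $S$ defined by $f_i\,dx+dy$, and let $N_i$ be its normal bundle. The function $\sigma_0f_i$ satisfies a monic equation whose coefficients are polynomials of degree $O(\delta)$. So the polar divisor of $f_i\,dx+dy$ has degree $O(\delta)$ on $H$, and $N_i\cdot H\le O(\delta)$. Restricting the form to the preimage of a general line gives $-N_i\cdot H\le H\cdot(H+K_S)=O(\delta)$. Now~\eqref{mu} and~\eqref{principle} show that $\|N_i\|=O(\delta)$, and then that $\mu(\cF_i)=O(\delta^2)$.

By Lemma~\ref{seid}, $O(\delta^2)$ blow-ups make the singular points of $\cF_1$ elementary. They preserve~\eqref{size}, hence all the estimates above, and we repeat the process for $\cF_2,\dots,\cF_w$. We keep the name $S$ for the final surface.

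Let $\Gamma_0$ be the sum of the components of $\Gamma$ which lie over $B$ or are contracted in $\PP^2$. It has normal crossings and $O(\delta^2)$ components, and $\Gamma_0\cdot H=O(\delta)$. By adjunction, $\Gamma_0\cdot(\Gamma_0+K_S)$ is at least twice the number of nodes minus twice the number of components. Hence $\|\Gamma_0\|=O(\delta)$ by~\eqref{principle}, and then $\Gamma_0$ has $O(\delta^2)$ nodes. This proves the estimate for $i=0$.

Every other component of $\Gamma$ dominates some $\cC_j\not\subset B$. On it $\partial_xF_j=f_i\,\partial_yF_j$ for some $i$, so it is $\cF_i$-invariant, and we assign it to $\Gamma_i$. The estimate for $i\ge1$ follows from Proposition~\ref{fol}. Finally, $S$ is unramified over the general point of each $\cC_j\not\subset B$, so $\Gamma\cdot H\ge(d-\deg B)H^2\ge\frac d2H^2$ for large $s$.
\end{proof}

\subsection{Proof of the additive bound}

\begin{proof}[Proof of Theorem~\ref{main2}(1)]
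The numbers $s$ and $\ell$ do not change if $\chi$ is replaced by a Galois conjugate. For $N\ge2$, the sum of the primitive $N$-th roots of unity is $0$ or $\pm1$, and so their mean is at most $\frac12$. Since $1-\cos2\pi\beta\le2\pi\min(\beta,1-\beta)$, the mean of $\min(\beta_i,1-\beta_i)$ over the conjugates of $\chi$ is at least $\frac1{4\pi}>\frac1{13}$. Choose a conjugate with $\sum\min(\beta_i,1-\beta_i)\deg F_i\ge d/13$. This condition is preserved by $\chi\mapsto\bar\chi$. By Lemma~\ref{mixed} we may therefore assume both $s=\dim W$ and $k\ge d/13$. We may also assume that $s$ is large and that $s-\ell\ge225$.

Let $S$ and $\Gamma$ be as in Proposition~\ref{model}, and let $Y$ be the blow-up of $Q=Q(\Gamma)$. Apply section~\ref{ssec-av} to the strict transform $R=\sum R_i$ of $\Gamma=\sum\Gamma_i$. Put $\theta_q=\sum_i\theta_q(\Gamma_i)$. Since $R_i\cdot R_j\ge0$ for $i\ne j$, and $\delta^2\le4d_R^2/s^2$, we get from~\eqref{moments}
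\begin{equation}\label{key}
\sum_e\bigl(v_e+(\nu_e-m_e)^2\bigr)=-R^2\le-\sum_iR_i^2\le\sum_{q\in Q}\theta_q+O(d_R^2/s^2).
\end{equation}
One has $\theta_q\le\min(25,m_q)$. By Lemmas~\ref{rho} and~\ref{xi}, $r_q\le\min(\ell,m_q)$, and $r_q\le m_q-1$ whenever $\theta_q\ne0$. In all cases $\theta_q\le m_q^2/(r_q+1)$.

Call a basis vector \emph{small} if it is $e_q$ with $m_q<225$, and \emph{large} otherwise. We compare the two sides of~\eqref{key} term by term. The resulting inequalities are obvious when $r_q=0$, so let $r_q\ge1$.

Let $e_q$ be small. Since $\lambda(r)\ge\frac1r-\frac2s$, inequalities~\eqref{var} and~\eqref{elem} give
\[
v_q+(\nu_q-m_q)^2\ge\frac{m_q^2}{r_q+1}-\frac2s\nu_q^2\ge\theta_q-\frac2s\nu_q^2 .
\]
Moreover $\lambda(r)\ge\frac1{3r}$ for $r\le s/2$, so $\nu_q^2\le675v_q$. By~\eqref{tau} and Corollary~\ref{tausmall},
\begin{equation}\label{smallsum}
\sum_{e\text{ small}}\nu_e^2\le675\,\tau d_R^2=O(d_R^2/s).
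\end{equation}

Let $e_q$ be large. If $r_q\le s/2$, then $\lambda(r_q)m_q^2\ge m_q/3\ge75$. If $r_q>s/2$, then $\lambda(r_q)m_q^2\ge(s-r_q)r_q/(s+1)\ge(s-\ell)/3\ge75$. Apply~\eqref{elem} with $a=\lambda(r_q)/2\le\frac12$. This gives $\frac12v_q+(\nu_q-m_q)^2\ge25$, and hence
\[
v_q+(\nu_q-m_q)^2\ge\theta_q+\tfrac12v_q .
\]

Each remaining basis vector contributes at least $v_e$ to the left hand side of~\eqref{key}. Cancelling $\sum\theta_q$ and using~\eqref{smallsum}, we obtain
\[
\sum_{e\text{ large}}v_e=O(d_R^2/s^2).
\]
On the other hand, by~\eqref{moments},~\eqref{smallsum} and Corollary~\ref{tausmall}, $\sum_{e\text{ large}}\nu_e^2\ge d_R^2/2$ for large $s$. Since $r_e\le\ell<s$ for all $e$, inequality~\eqref{var} gives
\[
\sum_{e\text{ large}}v_e\ge\lambda(\ell)\,\frac{d_R^2}2\ge\frac{s-\ell}{2s^2}\,d_R^2 .
\]
Comparing the two estimates, we conclude that $s-\ell=O(1)$.
\end{proof}

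\section{Applications and examples}\label{sec-ex}

\begin{proof}[Proof of Theorem~\ref{main}]
By the Zariski-Lefschetz theorem, the complement of $\cC$ in a generic affine chart has the same fundamental group as $\CC^3\setminus\{F=0\}$. So $\Delta_{\cC,\e}$ is the characteristic polynomial of the monodromy on $H_1$ of the Milnor fiber $\{F=1\}$, which is a cyclic cover of $U$ of degree $\deg F$. Hence a root $\zeta$ satisfies $\zeta^{\deg F}=1$, and its multiplicity is $\dim H^1(U,\chi)$, where $\chi$ takes a meridian of $\cC_i$ to $\zeta^{\e_i}$.

Since $\zeta^{\e_i}\neq1$ for all $i$, the number $\zeta$ is not an eigenvalue of the monodromy on $H^0$ of any local Milnor fiber. By the Wang sequence, $\dim H^1(B_P\setminus\cC,\chi)$ is at most the multiplicity of $\zeta$ in $\Delta_{\cC,\e,P}$. Now apply Theorem~\ref{main2}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
(1) The root $1$ has multiplicity $r-1$. Every other root has $\ell\ge1$, so $s\le6\ell+6\le12\ell$. The local polynomials of a node and of a cusp are $t-1$ and $t^2-t+1$.

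(2) Here $\ell\le1$, so by Lemma~\ref{mixed} we may assume $s=\dim W$. The set $Q(\cC)$ consists of the triple points, there are at most $d(d-1)/6$ of them, and $r_q\le1$. Proposition~\ref{welch} gives $\frac s{s+1}d^2\le\frac34d(d-1)$, so $s<3$. The nine lines $(x^3-y^3)(y^3-z^3)(z^3-x^3)=0$ have $s=2$ (cf.~\cite{CL}).

(3) Let $\chi$ be the character of $F^{1/6}$. A point $(u,v)$ gives the equivariant map $(uF^{-1/2},vF^{-1/3})$ from $V$ to the elliptic curve $E_0:u^2+v^3=1$ (cf.~\cite{CL}). If this map is constant, its value is fixed by a non-trivial automorphism of $E_0$, and the point is torsion. The group ${\rm Hom}(\Alb(V),E_0)$ is discrete in $H^0(V,\Omega_V^1)$. So pulling back the invariant differential embeds the Mordell-Weil group, modulo torsion, as a discrete subgroup of $W$ or $W'$, and the rank is at most $2s$. Each local fundamental group is generated by $m$ meridians and $\chi$ is non-trivial on it, so $\ell\le m-1$. Now apply Theorem~\ref{main2}.
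\end{proof}

\begin{example}
Let $\cC$ be the union of $m\ge3$ general members of a general pencil of plane curves of any degree, and let $\zeta^m=1$, $\zeta\ne1$. The singular points are ordinary $m$-fold points, with local polynomial $(t-1)(t^m-1)^{m-2}$, so $\ell=m-2$. The pencil induces a surjection of $\pi_1(U)$ onto the fundamental group of $\PP^1$ minus $m$ points, through which $\chi$ factors. Hence $s\ge m-2$. Thus the bound $s\le\ell+c$ is within $c$ of the truth for every value of $\ell$.
\end{example}

\begin{example}
The constant $c$ cannot be omitted: the curve of degree $12$ with $39$ cusps constructed in~\cite{CL} has $s=4$ and $\ell=1$. For a curve with nodes and $\kappa$ cusps, Proposition~\ref{welch} gives $\kappa\ge\frac{s}{3(s+1)}d^2$. With $d=12$ and $s=4$ this is $\kappa\ge38.4$, so that curve has the least possible number of cusps.
\end{example}

\begin{example}
Let $F=F_0L_1^2\cdots L_n^2$, where $F_0=0$ is a smooth conic and the $L_i=0$ are distinct tangent lines, and let $\zeta=-1$. The local polynomials are $(t-1)(t^3+1)$ and $t^2-1$, so $\ell=1$. On the double cover $\PP^1\times\PP^1$ branched along the conic, each tangent line splits into two rulings $L_i'$ and $L_i''$. The divisors $\sum a_i(L_i'-L_i'')$ with $\sum a_i=0$ are the residues of anti-invariant logarithmic $1$-forms, so $s\ge n-1$. Hence Theorem~\ref{main} fails without the assumption that $\zeta^{\e_i}\ne1$ for all $i$.
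\end{example}

\end{document}
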